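# Elliptic Ruijsenaars–Schneider models and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a scheme for completing the phase space of an elliptic many-body system so that its commuting integrals define a proper map. We apply it to the elliptic Ruijsenaars–Schneider models of all reduced irreducible root systems, to the van Diejen model with nine couplings, and to the elliptic Calogero–Moser models. In each case we prove that the generic level set is an open subset of an abelian variety on which the flows are linear, and we express the solutions through theta functions. For $E_8$ the abelian varieties are principally polarized of dimension eight.

## 1. Introduction

Many-body systems of Calogero–Moser (CM) and Ruijsenaars–Schneider (RS) type are attached to root systems [OP], [RS], and a basic problem is to integrate their equations of motion for every root system. For the models with spin there are uniform methods. Li [L] realized hyperbolic spin RS models in the coboundary dynamical Poisson groupoids of Etingof and Varchenko [EV], and reduced their flows to a factorization problem. Hurtubise and Markman [HM2] treated elliptic analogs for arbitrary reductive groups by algebraic geometry. However, no such reduction is known to solve the spinless elliptic models for a general root system.

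In type $A$ these models were solved in theta functions by Krichever [K] and by Krichever and Zabrodin [KZ]. For the other root systems, commuting integrals are available [Ch1], [Ch2], [vD], [KH1], [KH2], [EFMV], [Ra], and so are Lax pairs [DP], [BCS], [C]. But the Lax matrices are large (of size at least $240$ for $E_8$), and they have not led to a uniform solution. Hurtubise and Markman [HM1] described the CM models as Hitchin systems for a non-semisimple group, and left open the problem of enlarging the phase space so that the level sets become abelian varieties. This is also the structure required by Seiberg–Witten theory [Do]. For the $BC_n$ CM model and for rank one, see [ACL1] and [ACL2]. For the relativistic models of higher rank outside type $A$, we know of no earlier proof.

We solve this problem for both the RS and the CM models. Let $n$ be the rank and $W$ the Weyl group. Theorems 4.5 and 5.1 say the following.

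(a) The phase space is a dense open subset of a Poisson variety $M$ whose algebra of regular functions is a Poisson commutative polynomial ring $\mathbb C[H_1,\dots,H_n]$. The map $H:M\to\mathbb C^n$ is proper with connected fibers.

(b) All flows are complete on $M$. Thus the $W$-invariant elliptic functions of the positions are meromorphic functions of time, for every solution.

(c) The generic fiber of $H$ is an abelian variety of dimension $n$, and the flows on it are linear. It carries a polarization whose type is determined by the root data.

(d) On such a fiber, the $W$-invariant theta functions of the positions are proportional to theta functions of the times.

No Lax matrix is used. We construct a filtered sheaf of Poisson algebras on the configuration space. A reflection of the positions, combined with Gelfand's commutativity trick, produces the integrals. The filtration then degenerates the level sets to an abelian variety which is known in advance.

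Several ingredients come from earlier work. Elliptic CM Hamiltonians were first described as global sections of sheaves of Cherednik algebras in [E], [EFMV]. In the relativistic case, our conditions along divisors are classical analogs of the residue conditions of [GKV] and [Ra]. Our filtration follows the Bruhat filtrations of Rains [Ra] and of the theory of Coulomb branches [BFN], [FMP]. The local construction in Proposition 4.4 is modeled on folded galleries [GL]. We prove what we need of these constructions directly.

Sections 2 and 3 contain the general scheme: the first constructs the integrals and the second integrates the flows. In Section 4 we verify its hypotheses for the RS and van Diejen models, and in Section 5 for the CM models. In Section 6 we write down the basic Hamiltonians, work out the case of $E_8$, and prove a Langlands duality for the level sets.

## 2. Filtered Poisson algebras and commuting integrals

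Let $R\subset\mathfrak h^*$ be a reduced irreducible root system of rank $n$, where $\mathfrak h$ is the complex span of the coroots. Let $W$ be its Weyl group, and $Q^\vee\subset P^\vee$ the coroot and coweight lattices. We fix a $W$-invariant lattice $\Gamma\subset\mathfrak h$ of rank $2n$ and set

$$\widehat W=W\ltimes\Gamma,\qquad X=\mathfrak h/\Gamma,\qquad \pi:X\to Y=X/W .$$

For $\alpha\in R$, the discrete group $\Gamma_\alpha=\{z\in\mathbb C\mid z\alpha^\vee\in\Gamma\}$ contains $\alpha(\Gamma)$, so it is a lattice. The corresponding elliptic curves generate $X$. Hence $X$ is an abelian variety and $Y$ is a normal projective variety. By GAGA, we need not distinguish between coherent analytic and algebraic sheaves on $Y$.

The hyperplanes $\alpha(x)=\omega$, with $\omega\in\Gamma_\alpha$, will be called the *mirrors* of $\alpha$. They are the fixed hyperplanes of the reflections in $\widehat W$. The *standard lattice* is $\Gamma=Q^\vee+\tau Q^\vee$ with $\operatorname{Im}\tau>0$, for which $\Gamma_\alpha=\Lambda:=\mathbb Z+\tau\mathbb Z$. Other choices of $\Gamma$ include those of the twisted models.

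Let $\mathcal A$ be a sheaf of Poisson algebras on $Y$ without zero divisors. Suppose it is the union of coherent $\mathcal O_Y$-modules $\mathcal O_Y=\mathcal A_0\subset\mathcal A_1\subset\cdots$ with $\mathcal A_d\mathcal A_e\subset\mathcal A_{d+e}$. Put

$$M=\operatorname{Spec}_Y\mathcal A,\qquad M_0=\operatorname{Spec}_Y\operatorname{gr}\mathcal A,$$

and let $\rho:M\to Y$ be the projection.

**Definition 2.1.** We call $\mathcal A$ *admissible* if the following conditions hold.

A1. $H^0(Y,\operatorname{gr}\mathcal A)=\mathbb C[h_1,\dots,h_n]$ is a polynomial ring in homogeneous elements of degrees $d_i>0$, and $\operatorname{gr}\mathcal A$ is a finitely generated module over $\mathcal O_Y[h_1,\dots,h_n]$.

A2. The algebra $\mathcal A$ has an involution $\iota$, covering the map $x\mapsto -x$ of $Y$, which preserves the filtration and reverses the bracket. It acts as $1$ on $H^0(Y,\operatorname{gr}\mathcal A)$ and as $-1$ on $H^1(Y,\operatorname{gr}\mathcal A)$.

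A3. For some $b_0\in\mathbb C^n$, the map $h=(h_1,\dots,h_n):M_0\to\mathbb C^n$ is smooth along $h^{-1}(b_0)$, and this fiber is isomorphic to $X$ over $Y$.

A4. Over a dense Zariski open subset of $Y$, the Poisson scheme $M$ is a symplectic manifold $P$ of dimension $2n$.

We think of $P$ as the original phase space and of $M$ as its completion.

**Theorem 2.2.** *Let $\mathcal A$ be admissible. Then each $h_i$ is the symbol of a section $H_i\in H^0(Y,\mathcal A_{d_i})$. Moreover, $H^0(Y,\mathcal A)=\mathbb C[H_1,\dots,H_n]$ is a polynomial ring, and $\{H_i,H_j\}=0$.*

*Proof.* Consider the long exact cohomology sequence of

$$0\to\mathcal A_{d-1}\to\mathcal A_d\to\operatorname{gr}_d\mathcal A\to0 .$$

It is the direct sum of its two $\iota$-eigensequences. By A2 and induction on $d$, the involution acts as $1$ on $H^0(Y,\mathcal A_d)$ and as $-1$ on $H^1(Y,\mathcal A_d)$. Therefore the connecting map $H^0(Y,\operatorname{gr}_d\mathcal A)\to H^1(Y,\mathcal A_{d-1})$ vanishes. It follows that $\operatorname{gr}H^0(Y,\mathcal A)=\mathbb C[h_1,\dots,h_n]$, which gives the first two assertions. Finally, if $F$ and $G$ are global sections, so is their bracket, and

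$$\{F,G\}=\iota\{F,G\}=-\{\iota F,\iota G\}=-\{F,G\}.\qquad\square$$

## 3. Exact solvability and abelian varieties

Throughout this section $\mathcal A$ is admissible. We write

$$H=(H_1,\dots,H_n):M\to\mathbb C^n,\qquad Z_b=H^{-1}(b),\qquad V_i=\{H_i,\cdot\,\}.$$

**Proposition 3.1.**

(a) *The map $(\rho,H):M\to Y\times\mathbb C^n$ is finite and surjective. The map $H$ is proper, and every $Z_b$ is connected of pure dimension $n$.*

(b) *The vector fields $V_i$ generate a holomorphic action $\phi_t$ of $\mathbb C^n$ on $M$. In particular, for any initial point, the position $x(t)\in Y$ is a holomorphic function of $t\in\mathbb C^n$.*

*Proof.* (a) Over an affine open subset of $Y$, lift homogeneous generators of the module in A1 to $\mathcal A$. By induction on the degree, the lifts generate $\mathcal A$ over $\mathcal O_Y[H_1,\dots,H_n]$. So $(\rho,H)$ is finite. It is surjective because $M$ is irreducible of dimension $2n$. Since $Y$ is projective, $H$ is proper.

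Each $Z_b$ is finite over $Y$ and is cut out by $n$ equations, so it has pure dimension $n$. Theorem 2.2 gives $H_*\mathcal O_M=\mathcal O_{\mathbb C^n}$, and the fibers are connected by Zariski's connectedness theorem.

(b) The $V_i$ are commuting derivations of $\mathcal O_M$ which annihilate the $H_j$. Their local flows preserve the compact sets $Z_b$, hence they are complete. $\square$

Let $B\subset\mathbb C^n$ be the set of those $b$ for which $H$ is smooth along $Z_b$. It is Zariski open because $H$ is proper.

**Proposition 3.2.** *The set $B$ is nonempty. There exist a smooth projective family $\mathcal Z\to\widetilde B$ over a connected smooth base, and a morphism $\mathcal Z\to Y$ which is finite and surjective on each fiber, such that $X\to Y$ and all the maps $Z_b\to Y$, $b\in B$, occur among the fibers.*

*Proof.* Introduce the Rees algebra $\widetilde{\mathcal A}=\bigoplus_d\mathcal A_d\,\epsilon^d\subset\mathcal A[\epsilon]$. Let $\widetilde M$ be its spectrum over $Y$, and put

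$$\widetilde H=(\epsilon,\epsilon^{d_1}H_1,\dots,\epsilon^{d_n}H_n):\widetilde M\to\mathbb C^{n+1}.$$

As in Proposition 3.1, the map $\widetilde M\to Y\times\mathbb C^{n+1}$ is finite and surjective, so $\widetilde H$ is proper. The locus $\epsilon\neq0$ is $M\times\mathbb C^*$. The locus $\epsilon=0$ is the Cartier divisor $M_0$, on which $\widetilde H=(0,h)$.

By A3, this divisor is nonsingular along $h^{-1}(b_0)\cong X$, and $h$ is a submersion there. Hence $\widetilde M$ is nonsingular and $\widetilde H$ is a submersion along that fiber. The set $\widetilde B\subset\mathbb C^{n+1}$ over which $\widetilde H$ is smooth is therefore a Zariski open set containing $(0,b_0)$.

For $\epsilon\ne0$, the point $(\epsilon,\epsilon^{d_1}b_1,\dots,\epsilon^{d_n}b_n)$ lies in $\widetilde B$ exactly when $b\in B$, and its fiber is $Z_b$. Take $\mathcal Z=\widetilde H^{-1}(\widetilde B)$. $\square$

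**Theorem 3.3.** *For $b\in B$, the flows act transitively on $Z_b$ and identify it with an abelian variety $\mathbb C^n/\Lambda_b$, on which $V_i=\partial/\partial t_i$. The Poisson structure is symplectic on $H^{-1}(B)$, the $Z_b$ are Lagrangian, and $Z_b\cap P$ is a dense open subset of $Z_b$.*

*Proof.* The variety $Z_b$ is smooth, connected and projective. It meets $P$ because it maps onto $Y$. On $Z_b\cap P$ the differentials $dH_i$ are independent and the bracket is nondegenerate. So $V_1\wedge\dots\wedge V_n$ is a nonzero section of the anticanonical bundle of $Z_b$.

By Proposition 3.2, $c_1(Z_b)=0$, since this is true of $X$. An effective divisor on a projective manifold whose cohomology class vanishes is empty. Hence the $V_i$ are independent at every point of $Z_b$. All orbits of $\mathbb C^n$ in $Z_b$ are then open, so there is just one. Its stabilizer $\Lambda_b$ is discrete and cocompact, and $\mathbb C^n/\Lambda_b$ is projective.

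A covector in the kernel of the Poisson tensor annihilates the $V_i$, so it is a combination of the $dH_i$. It must vanish, because the $V_i$ are independent. Thus the bracket is nondegenerate, and the fibers are Lagrangian since $\{H_i,H_j\}=0$. $\square$

To describe the positions, we recall the theorem of Looijenga [Lo] and Bernstein–Schwarzman [BS]. Let $\Gamma$ be the standard lattice, and normalize the invariant form so that short coroots have square length $2$. A theta function of level $k$ is an entire function on $\mathfrak h$ such that

$$\vartheta(x+\gamma_1+\tau\gamma_2)=e^{-k\pi i\tau(\gamma_2,\gamma_2)-2k\pi i(\gamma_2,x)}\,\vartheta(x),\qquad\gamma_1,\gamma_2\in Q^\vee .$$

The theorem states that the $W$-invariant theta functions form a polynomial ring in generators $\vartheta_0,\dots,\vartheta_n$ of levels $g_0=1,g_1,\dots,g_n$. Here $\sum_{i\geq1} g_i\alpha_i^\vee$ is the coroot of the highest root. Consequently $Y$ is the weighted projective space $\mathbb P(g_0,\dots,g_n)$.

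**Theorem 3.4.** *Let $b\in B$. Fix an origin in $Z_b$, and let $x(t)\in Y$ be the position at time $t$ of the solution starting at $t_0\in\mathbb C^n/\Lambda_b$.*

(a) *Let $D$ be an effective Weil divisor on $Y$ with $\pi^*D$ ample. Its pullback $D_b$ to $Z_b$ defines a polarization of the same type as $\pi^*D$. Let $\Theta_0$ be a theta function for $\Lambda_b$ with divisor $D_b$. If $f$ is a rational function on $Y$ with poles bounded by $kD$, then*

$$f(x(t))=\Theta(t+t_0)/\Theta_0(t+t_0)^k$$

*as long as $x(t)\notin D$. Here $\Theta$ is a theta function of order $k$, that is, an entire function with the factors of automorphy of $\Theta_0^k$.*

(b) *For the standard lattice, $Z_b$ has a polarization whose type is the list of elementary divisors of the Gram matrix of $Q^\vee$. There are theta functions $\Theta_i$ of orders $g_i$ for this polarization, independent of $t_0$, such that*

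$$[\vartheta_0(x(t)):\dots:\vartheta_n(x(t))]=[\Theta_0(t+t_0):\dots:\Theta_n(t+t_0)]\quad\text{in }\mathbb P(g_0,\dots,g_n).\tag{3.1}$$

*Proof.* (a) The singular locus of $Y$ has codimension at least two, and so does its preimage in every fiber of $\mathcal Z$. Pull $D$ back over the smooth locus of $Y$ and take the closure. This gives a Cartier divisor on the manifold $\mathcal Z$, whose restrictions to $X$ and $Z_b$ are $\pi^*D$ and $D_b$. Its cohomology class is locally constant in the family.

Since $Y$ is a finite quotient of $X$, some multiple of $D$ is Cartier and ample. Thus $D_b$ is ample, because $Z_b\to Y$ is finite, and it has the type of $\pi^*D$. The function $\Theta=\Theta_0^k\,\rho^*f$ has no poles, which proves the formula.

(b) Consider the reflection $x\mapsto s_\alpha x+(k+l\tau)\alpha^\vee$. On its mirror, the factor of automorphy of $\vartheta_0$ equals $e^{\pi ikl(\alpha^\vee,\alpha^\vee)}=1$. So $\vartheta_0$ has even order along every mirror. The mirrors are the only ramification divisors of $\pi$, hence the divisor of $\vartheta_0$ is $\pi^*D$ for a Weil divisor $D$. Its type is the one stated.

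Apply (a) to $f=\vartheta_i/\vartheta_0^{g_i}$ to define $\Theta_i$. This proves (3.1) where $\Theta_0\neq0$. If $N$ is a common multiple of the $g_i$, the $\Theta_i^{N/g_i}$ are the pullbacks of the sections $\vartheta_i^{N/g_i}$ of the line bundle $\mathcal O(ND)$. So they have no common zero, and (3.1) holds everywhere by continuity. $\square$

**Remark 3.5.** (a) The lattice $\Lambda_b$ is computed by quadratures. In Darboux coordinates $(x,p)$ on $P$, solve $H(x,p)=b$ for $p=p(x,b)$. Differentiating in $b$ shows that the one-forms dual to the $V_i$ are $dt_i=\langle\partial p/\partial b_i,dx\rangle$. Their periods form $\Lambda_b$. The $2n$ basic cycles are obtained by deforming loops in $X$ which represent a basis of $\Gamma$, as in Proposition 3.2.

(b) We do not identify $Z_b$ with the Jacobian or Prym variety of a curve, and we do not give closed formulas for the coefficients of the $\Theta_i$ as functions of $b$.

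## 4. The elliptic Ruijsenaars–Schneider and van Diejen models

Let $\sigma_\alpha$ be the Weierstrass function of $\Gamma_\alpha$, and let $\eta_\alpha:\Gamma_\alpha\to\mathbb C$ be its quasi-period homomorphism. We drop the subscript for the lattice $\Lambda$. A model is specified by a lattice $L\subset\mathfrak h$ and functions $c_{\alpha,k}$, for $\alpha\in R$ and $k\in\mathbb Z$, of one of two kinds.

**(I) The RS models.** Here $R$ and $\Gamma$ are arbitrary, $L=P^\vee$, and

$$c_{\alpha,k}(x)=\frac{\sigma_\alpha(\alpha(x)+m_\alpha)}{\sigma_\alpha(\alpha(x))},$$

where the couplings $m_\alpha\notin\Gamma_\alpha$ are constant on $W$-orbits.

**(II) The van Diejen model.** Here $R=C_n$, $\Gamma=\Lambda^n$ and $L=\mathbb Z^n$. For the short roots, $c_{\alpha,k}$ is as in (I), with coupling $m$. For the long roots $\alpha=\pm2x_i$,

$$c_{\alpha,k}(x)=\frac{\prod_{j\in J_k}\sigma(\pm x_i+m_j)}{\sigma(\pm2x_i)},\qquad 2m_j\notin\Lambda,$$

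where $J_k=\{1,2,3,4\}$ for even $k$ and $J_k=\{5,6,7,8\}$ for odd $k$.

In both cases the dominant elements of $L$ form a free monoid $L^+$, with generators $\lambda_1,\dots,\lambda_n$. The function $c_{\alpha,k}$ depends only on $\alpha(x)$. Its poles are simple and are exactly the mirrors of $\alpha$. For $w\in W$, $\mu\in L$ and $\gamma\in\Gamma$,

$$c_{w\alpha,k}(wx)=c_{\alpha,k}(x)=c_{-\alpha,k}(-x),\qquad c_{\alpha,k+\alpha(\mu)}=c_{\alpha,k},\qquad c_{\alpha,k}(x+\gamma)=e^{\kappa_{\alpha,k}(\gamma)}c_{\alpha,k}(x).\tag{4.1}$$

Here $\kappa_{\alpha,k}(\gamma)=m_\alpha\eta_\alpha(\alpha(\gamma))$, except for the long roots of (II), where it is $\eta(\pm\gamma_i)\sum_{j\in J_k}m_j$. We extend these homomorphisms $\mathbb R$-linearly to $\mathfrak h$.

Write $c_\alpha=c_{\alpha,0}$, except for the long roots of (II). Those roots take even values on $L$, and for them we only use $c_\alpha^2:=c_{\alpha,0}c_{\alpha,1}$. For $\mu\in L$, set

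$$r_\mu=\prod_{\alpha\in R}\ \prod_{0\le k<\alpha(\mu)}c_{\alpha,k}=\prod_{\alpha(\mu)>0}c_\alpha^{\alpha(\mu)} .$$

Then $r_\mu(-x)=r_{-\mu}(x)$, and $r_\mu$ has a pole of order exactly $|\alpha(\mu)|$ along each mirror of $\alpha$. Also $r_\mu(x+\gamma)=e^{\langle\kappa(\gamma),\mu\rangle}r_\mu(x)$, where

$$\kappa=\tfrac12\sum_{\alpha>0}(\kappa_{\alpha,0}+\kappa_{\alpha,1})\,\alpha:\mathfrak h\to\mathfrak h^*$$

is $W$-equivariant.

The momenta range over the torus $T=\operatorname{Hom}(L,\mathbb C^*)$, with characters $e^\mu=e^{\langle p,\mu\rangle}$. We give $\mathfrak h\times T$ the canonical bracket, for which $\{e^\mu,f(x)\}=(\partial_\mu f)e^\mu$. The group $\widehat W$ acts symplectically: $W$ acts diagonally, and $\gamma\in\Gamma$ acts by $(x,p)\mapsto(x+\gamma,p-\kappa(\gamma))$. The phase space of the model is

$$P=(\mathfrak h^\circ\times T)/\widehat W,$$

where $\mathfrak h^\circ$ consists of the points with trivial stabilizer in $\widehat W$ at which no $c_{\alpha,k}$ vanishes.

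The functions $E^\mu=r_\mu e^\mu$ are $\Gamma$-invariant and are permuted by $W$. Directly from the definitions, we find $\{E^\mu,f\}=(\partial_\mu f)E^\mu$ and

$$E^\mu E^\nu=\prod_{\alpha(\mu)>0>\alpha(\nu)}(c_\alpha c_{-\alpha})^{\min(\alpha(\mu),-\alpha(\nu))}\,E^{\mu+\nu},\tag{4.2}$$

$$\{E^\mu,E^\nu\}=-\frac12\sum_{\alpha(\mu)>0>\alpha(\nu)}\alpha(\mu)\alpha(\nu)\,\partial_{\alpha^\vee}\log(c_\alpha c_{-\alpha})\;E^\mu E^\nu.\tag{4.3}$$

We now describe what is added to $P$ over a mirror $\Pi=\{\alpha(x)=\omega\}$. For $x\in\Pi$ we have $\kappa(x)-s_\alpha\kappa(x)=\kappa(\omega\alpha^\vee)$. So $k_\Pi=\langle\kappa(x),\alpha^\vee\rangle$ is constant on $\Pi$, and $\kappa(\omega\alpha^\vee)=k_\Pi\alpha$. Put

$$z=\alpha(x)-\omega,\qquad y=e^{k_\Pi}e^{\alpha^\vee},\qquad \Sigma_\Pi=\{z=0,\ y=1\}.$$

Near a point of $\Sigma_\Pi$ we use the coordinates $z$, $q=\log y$, and $x',p'$, where the last two are the components of $x$ and $p$ along $\ker\alpha$. The reflection $s_\Pi\in\widehat W$ changes the signs of $z$ and $q$ and fixes $x',p'$. The symplectic form is $\frac12dq\wedge dz+dp'\wedge dx'$.

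Let $F=\sum a_\mu(x)e^\mu$ be a finite sum with meromorphic coefficients. We say that $F$ is *regular at $\Pi$* if the substitution $q=z\zeta$ leaves no pole along $z=0$, near the generic points of $\Sigma_\Pi$. A *simple pole at $\Pi$* is understood in the same sense. Regularity can be restated in two ways:

- for large $N$, the function $z^NF$ vanishes to order at least $N$ along $\Sigma_\Pi$;
- in the Laurent expansion $F=\sum_jz^jF_j(x',p)$, each $F_{-j}$ with $j>0$ is divisible by $(y-1)^j$.

The group $\widehat W$ permutes these conditions.

**Lemma 4.1.**

(a) *The $s_\Pi$-invariant functions which are regular at $\Pi$ form a Poisson algebra.*

(b) *Suppose $F$ has at most a simple pole at $\Pi$, and $F=y^k\,s_\Pi^*F$ for an integer $k$. Then $F$ is regular at $\Pi$.*

*Proof.* In the coordinates $(z,\zeta,x',p')$, the reflection changes only the sign of $z$. The functions in (a) are therefore holomorphic in $(z^2,\zeta,x',p')$. In these variables the form is $\frac14d\zeta\wedge d(z^2)+dp'\wedge dx'$, which is nondegenerate. This proves (a). For (b), note that $y=1+O(z)$, so the coefficient of $z^{-1}$ equals its own negative. $\square$

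Put $|\mu|=\sum_{\alpha>0}|\alpha(\mu)|$. This is a $W$-invariant norm.

**Definition 4.2.** For an open set $V\subset Y$, let $\mathcal A_d(V)$ consist of the $W$-invariant sums

$$F=\sum_{\mu\in L,\ |\mu|\le d}f_\mu E^\mu$$

such that the $f_\mu$ are meromorphic on $\pi^{-1}(V)$ and holomorphic off the mirrors, and $F$ is regular at every mirror. Let $\mathcal A=\bigcup_d\mathcal A_d$.

**Proposition 4.3.** *$\mathcal A$ is a sheaf of Poisson algebras. The formula $\iota(f(x)E^\mu)=f(-x)E^\mu$ defines an involution of $\mathcal A$ which preserves the filtration and reverses the bracket.*

*Proof.* The structure functions in (4.2) are holomorphic off the mirrors. The same holds for (4.3), since each logarithmic derivative of $c_\alpha c_{-\alpha}$ is multiplied there by a positive power of $c_\alpha c_{-\alpha}$. Together with Lemma 4.1(a), this proves the first assertion.

The structure functions in (4.2) are even in $x$, and the logarithmic derivatives in (4.3) are odd. So $\iota$ preserves products and reverses brackets. It also commutes with $W$. It remains to check that it preserves regularity at the mirrors.

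The involution is the pullback by the map

$$(x,p)\mapsto(-x,\,p+\psi(x)),\qquad e^{\langle\psi,\mu\rangle}=\frac{r_\mu}{r_{-\mu}}=\prod_{\alpha>0}\Big(\frac{c_\alpha}{c_{-\alpha}}\Big)^{\alpha(\mu)}.$$

This map is biholomorphic over the generic points of $\Pi$. So it suffices to show that it sends $\Sigma_\Pi$ to $\Sigma_{-\Pi}$. We have

$$r_{\alpha^\vee}(s_\Pi x)=r_{\alpha^\vee}(s_\alpha x+\omega\alpha^\vee)=e^{2k_\Pi}\,r_{-\alpha^\vee}(x).$$

The pole of $r_{\alpha^\vee}$ along $\Pi$ has order two, so $r_{\alpha^\vee}(s_\Pi x)/r_{\alpha^\vee}(x)=1$ on $\Pi$. Hence $r_{\alpha^\vee}/r_{-\alpha^\vee}=e^{2k_\Pi}$ on $\Pi$. Since $k_{-\Pi}=-k_\Pi$, the pullback of $e^{k_{-\Pi}}e^{\alpha^\vee}$ equals $y$ over $\Pi$, as required. $\square$

The next proposition is the main step. We write $W_\lambda$ for the stabilizer of $\lambda$ in $W$, and $[\lambda]$ for the basis elements of the monoid algebra $\mathbb C[L^+]$.

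**Proposition 4.4.** *The maps which send $F\in\mathcal A_d$ to $\sum_{\lambda\in L^+,\,|\lambda|=d}f_\lambda\,[\lambda]$ define an isomorphism of sheaves of algebras*

$$\operatorname{gr}\mathcal A\ \cong\ \bigoplus_{\lambda\in L^+}(\pi_*\mathcal O_X)^{W_\lambda}\,[\lambda]\ \subset\ \pi_*\mathcal O_X\otimes\mathbb C[L^+].\tag{4.4}$$

*Proof.* We first show that the map is well defined. Let $F\in\mathcal A_d$ and $|\lambda|=d$, and fix a mirror $\Pi$ of $\alpha$. The function $t\mapsto|\lambda+t\alpha^\vee|$ is convex, symmetric about $t=-\alpha(\lambda)/2$, and has a corner there. So the exponents of $F$ which lie in $\lambda+\mathbb Z\alpha^\vee$ belong to the segment $[s_\alpha\lambda,\lambda]$.

Let $j$ be the largest pole order along $\Pi$ among the corresponding coefficients $f_\mu r_\mu$. If $j>0$, the coefficient of $z^{-j}$ in this part of $F$ is nonzero and divisible by $(y-1)^j$, because divisibility can be tested on each coset of $\mathbb Z\alpha^\vee$ separately. Hence $j\le|\alpha(\lambda)|$, which is the pole order of $r_\lambda$. Thus $f_\lambda$ has no pole along $\Pi$, and so it is holomorphic. It is $W_\lambda$-invariant because $F$ is $W$-invariant. For the same reason, the kernel of the map is $\mathcal A_{d-1}$.

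Next, suppose that $\mu+\nu$ is dominant and $|\mu+\nu|=|\mu|+|\nu|$. Then no root takes opposite signs on $\mu$ and $\nu$. So both are dominant, and $E^\mu E^\nu=E^{\mu+\nu}$. This shows that the map is multiplicative.

It remains to prove surjectivity on stalks. Fix $x_0\in\mathfrak h$. Take a ball around it, for a $W$-invariant metric, so small that its $\widehat W$-translates are equal or disjoint and every mirror which meets it contains $x_0$. Let $U$ be the union of the translates. For $x\in U$, let $\bar x$ be the center of the ball containing $x$, and put

$$\tilde c_{\alpha,k}=e^{-\kappa_{\alpha,k}(\bar x)}c_{\alpha,k},\qquad \tilde e^{\,\mu}=e^{\langle\kappa(\bar x),\mu\rangle}e^\mu .$$

These functions are $\Gamma$-invariant on $U\times T$, and $W$ permutes them according to their indices. Near each mirror of $\alpha$ we have $y=\tilde e^{\,\alpha^\vee}$.

Let $\mathcal R$ be the algebra of finite sums $\sum a_\nu\tilde e^{\,\nu}$ with $a_\nu$ meromorphic and $\Gamma$-periodic on $U$. The affine Weyl group $W_a=W\ltimes Q^\vee$ acts on $L\otimes\mathbb R$. It also acts linearly on $\mathcal R$, a translation $\beta\in Q^\vee$ acting as multiplication by $\tilde e^{\,\beta}$. For $v\in L\otimes\mathbb R$ and $\nu\in L$, define

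$$r_{\nu,v}=\prod_{\alpha\in R}\ \prod_{\alpha(v)\le k<\alpha(\nu)}\tilde c_{\alpha,k}.$$

Let $\mathcal N_v\subset\mathcal R$ consist of the sums $\sum f_\nu r_{\nu,v}\tilde e^{\,\nu}$ with all $f_\nu$ holomorphic off the mirrors. By (4.1), $u\mathcal N_v=\mathcal N_{uv}$ for $u\in W_a$. Note also that $r_{\nu,0}\tilde e^{\,\nu}=E^\nu$.

Now let $\lambda\in L^+$ be nonzero (the case $\lambda=0$ is clear), and let $f$ be a holomorphic, $\Gamma$-periodic, $W_\lambda$-invariant function on $U$. We move $v$ from $\lambda$ to $0$ along a straight line. Let $1=t_0>t_1>\dots>t_l=0$ be the values $t\in[0,1]$ for which $\alpha(t\lambda)\in\mathbb Z$ for some root with $\alpha(\lambda)>0$. Put $v_j=t_j\lambda$. Let $G_j$ be the stabilizer of $v_j$ in $W_a$; it is a finite group containing $W_\lambda$, and $G_l=W$. Define

$$\varphi_j=\prod_{\alpha(\lambda)>0,\ \alpha(v_j)\in\mathbb Z}\tilde c_{\alpha,\alpha(v_j)},\qquad F_0=f\tilde e^{\,\lambda},\qquad F_j=\frac1{|W_\lambda|}\sum_{u\in G_j}u(\varphi_jF_{j-1})\quad(1\le j\le l).$$

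Let $C$ be the convex hull of $W\lambda$. We claim that:

1. $F_j\in\mathcal N_{v_j}$;
2. $F_j$ is regular at every mirror;
3. the exponents of $F_j$ lie in $v_j+(1-t_j)C$, and the coefficient of $\tilde e^{\,\lambda}$ is $f\varphi_1\cdots\varphi_j$.

All three statements hold for $j=0$. Assume them for $j-1$.

For (1), take a factor $\tilde c_{\alpha,k}$ of $r_{\nu,v_j}$. If $\alpha(\lambda)\le0$, then $\alpha(v_{j-1})\le\alpha(v_j)\le k$, so it is a factor of $r_{\nu,v_{j-1}}$. Suppose $\alpha(\lambda)>0$. Either $k=\alpha(v_j)$ and it is a factor of $\varphi_j$, or $k\ge\alpha(v_{j-1})$ by the choice of the $t_j$, and again it is a factor of $r_{\nu,v_{j-1}}$. Hence $\varphi_j\mathcal N_{v_{j-1}}\subset\mathcal N_{v_j}$. The latter space is stable under $G_j$, which gives (1).

For (2), let $R_j=\{\alpha\mid\alpha(v_j)\in\mathbb Z\}$. The function $\varphi_jF_{j-1}$ has at most simple poles at the mirrors of the roots in $R_j$, and it is regular at the other mirrors. The linear parts of $G_j$ preserve $R_j$, so the same is true of $F_j$. If $\alpha(v_j)=k\in\mathbb Z$, then $G_j$ contains the reflection $v\mapsto s_\alpha v+k\alpha^\vee$. So $F_j=y^k\,s_\Pi^*F_j$ near each mirror $\Pi$ of $\alpha$, and Lemma 4.1(b) applies.

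For (3), write an exponent of $F_{j-1}$ as $\nu=v_{j-1}+(1-t_{j-1})\xi$ with $\xi\in C$. Then

$$\nu-v_j=(1-t_{j-1})\xi+(t_{j-1}-t_j)\lambda\in(1-t_j)C,$$

and this is a vertex of $(1-t_j)C$ only if $\nu=\lambda$. The group $G_j$ preserves the polytope $v_j+(1-t_j)C$, of which $\lambda$ is a vertex. So $u\nu=\lambda$ forces $\nu=\lambda$. In that case $u$ fixes the line through $\lambda$ and $v_j$, hence the origin, so $u\in W_\lambda$. Since $f\varphi_1\cdots\varphi_j$ is $W_\lambda$-invariant, (3) follows.

Finally, $\varphi_1\cdots\varphi_l=r_{\lambda,0}$. Thus $F_l$ is a section of $\mathcal A$ whose exponents lie in $C$ and in which $E^\lambda$ has coefficient $f$. If $\nu\in C$ is dominant and different from $\lambda$, then $\lambda-\nu$ is a nonzero nonnegative combination of simple coroots, so $|\nu|<|\lambda|$. Therefore $F_l\in\mathcal A_{|\lambda|}$, and its symbol is $f[\lambda]$. $\square$

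**Theorem 4.5.** *For each of the models* (I) *and* (II), *the sheaf $\mathcal A$ is admissible, with $h_i=[\lambda_i]$. Hence Theorem 2.2 and all the results of Section 3 apply. In particular, the phase space $P$ carries $n$ commuting Hamiltonians*

$$H_i=\sum_{\mu\in W\lambda_i}E^\mu+(\text{terms with }|\mu|<|\lambda_i|),$$

*their generic level sets are dense open subsets of abelian varieties, and the flows on these are linear.*

*Proof.* By (4.4), the sheaves $\mathcal A_d$ are coherent and $\mathcal A_0=\mathcal O_Y$. The pole orders of the $f_\mu$ are bounded for each $d$, so $\mathcal A_d$ is a subsheaf of a coherent algebraic sheaf. By GAGA, its algebraic sections are those with rational coefficients $f_\mu$. These form a Poisson algebra without zero divisors.

The global sections of (4.4) form the ring $\mathbb C[L^+]=\mathbb C[h_1,\dots,h_n]$. Moreover, (4.4) is a submodule of a finitely generated module over the Noetherian sheaf of rings $\mathcal O_Y[h_1,\dots,h_n]$. This gives A1.

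We have $H^i(Y,(\pi_*\mathcal O_X)^{W_\lambda})=H^i(X,\mathcal O_X)^{W_\lambda}$, and $x\mapsto-x$ acts on $H^i(X,\mathcal O_X)$ as $(-1)^i$. With Proposition 4.3, this gives A2.

The group $W_\lambda$ is trivial for regular $\lambda$. So inverting $h_1\cdots h_n$ in (4.4) yields $\pi_*\mathcal O_X\otimes\mathbb C[L]$. Hence $M_0$ is $X\times(\mathbb C^*)^n$ over $(\mathbb C^*)^n$, which gives A3.

Over the image of $\mathfrak h^\circ$ the functions $r_\mu$ are units, so $M$ coincides there with $P$. This is A4. $\square$

## 5. The elliptic Calogero–Moser models

We now use $\mathfrak h\times\mathfrak h^*$, with $\Gamma$ acting trivially on the momenta. Attach to each mirror $\Pi$ a coupling $m_\Pi\ne0$, constant on $\widehat W$-orbits. For $\Pi=\{\alpha(x)=\omega\}$, we take the coordinates $z=\alpha(x)-\omega$, $q=\langle p,\alpha^\vee\rangle$ and $x',p'$. We introduce two charts by the substitutions

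$$q=\pm\,m_\Pi/z+z\zeta .\tag{5.1$_\pm$}$$

They do not depend on the sign of $\alpha$, and $\widehat W$ permutes the charts of each sign.

Let $\mathcal A_d$ be the sheaf of $\widehat W$-invariant polynomials $F$ of degree at most $d$ in $p$ with the following properties. Their coefficients are meromorphic, and holomorphic off the mirrors. For every mirror, $F$ has no pole along $z=0$ in either chart. The union $\mathcal A$ plays the role of the classical spherical Cherednik sheaf of [E], [EFMV].

**Theorem 5.1.** *The sheaf $\mathcal A$ is admissible, and the $h_i$ are basic $W$-invariant polynomials in $p$. Hence Theorem 2.2 and all the results of Section 3 apply.*

*Proof.* In both charts $s_\Pi$ changes only the sign of $z$, and $dq\wedge dz=\frac12d\zeta\wedge d(z^2)$. So $\mathcal A$ is a Poisson algebra, as in Lemma 4.1(a). The antisymplectic map $\iota(x,p)=(-x,p)$ takes $\Pi$ to $-\Pi=s_\alpha\Pi$ and interchanges the two signs in (5.1). Therefore it preserves $\mathcal A$. We claim that the top degree part in $p$ gives an isomorphism

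$$\operatorname{gr}\mathcal A\cong(\pi_*\mathcal O_X\otimes S\mathfrak h)^W.\tag{5.2}$$

To see that the top degree part has no pole along $\Pi$, consider the coefficient in $F$ of a monomial in $p'$. Expand it as $\sum_jz^jP_j(zq)$, where the $P_j$ are polynomials depending on $x'$. Substitute $zq=\pm m_\Pi+z^2\zeta$. Regularity means that $P_j^{(i)}(\pm m_\Pi)=0$ whenever $j+2i<0$. So for $j<0$, either $P_j=0$ or $\deg P_j\ge-j$. If $k$ is the largest degree of the $P_j$, it follows that the coefficient of $q^k$ contains no negative power of $z$.

For surjectivity, work on a small ball around a point $x_0$, with stabilizer $\widehat W_{x_0}$. Let $\mathcal N$ be the space of polynomials in $p$, with meromorphic coefficients holomorphic off the mirrors, which have no pole in the $+$ charts and at most simple poles in the $-$ charts. It is stable under $\widehat W_{x_0}$. For $\xi\in\mathfrak h$, consider the classical Dunkl operator

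$$D_\xi=\langle p,\xi\rangle-\sum_{\Pi\ni x_0}\frac{m_\Pi\,\alpha(\xi)}{2z}\,s_\Pi^*,$$

where $\alpha$ and $z$ belong to $\Pi$. The only part of $D_\xi$ which can violate the conditions at a given $\Pi$ is a multiple of $q-m_\Pi z^{-1}s_\Pi^*$. In the two charts this operator equals

$$z\zeta+m_\Pi z^{-1}(1-s_\Pi^*)\qquad\text{and}\qquad z\zeta-m_\Pi z^{-1}(1+s_\Pi^*).$$

The first preserves holomorphic functions, and the second preserves functions with at most a simple pole. So $D_\xi\mathcal N\subset\mathcal N$. For a holomorphic function $f(x)$, the sum

$$\sum_{u\in\widehat W_{x_0}}u\,(f\,D_{\xi_1}\cdots D_{\xi_d}1)$$

lies in $\mathcal N$. It is invariant, hence even in each $z$, so it has no simple poles either. It is therefore a germ of $\mathcal A_d$. Its symbol is $\sum_uu(f\prod_i\langle p,\xi_i\rangle)$, and such symbols span the stalk of the right side of (5.2).

Now A1 follows from (5.2) and Chevalley's theorem. Condition A2 follows from $H^i(Y,\operatorname{gr}\mathcal A)=(H^i(X,\mathcal O_X)\otimes S\mathfrak h)^W$. Since $M_0=(X\times\mathfrak h^*)/W$, condition A3 holds when $b_0$ is the image of a regular element of $\mathfrak h^*$. Over the locus where $W$ acts freely on $X$, the variety $M$ is the quotient of the cotangent bundle. This is A4. $\square$

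## 6. The basic Hamiltonians and Langlands duality

By Theorem 2.2, every global section of $\mathcal A$ is a polynomial in $H_1,\dots,H_n$. Its flow on $Z_b$ is a straight line in $\mathbb C^n/\Lambda_b$, whose velocity is the gradient of this polynomial at $b$. We now check that the usual Hamiltonians are global sections, so that the results above solve their equations of motion.

**Example 6.1.** In case (I), let $\lambda$ be minuscule. Then $\sum_{\mu\in W\lambda}E^\mu$ has at most simple poles at the mirrors, so it is a global section by Lemma 4.1(b). The canonical transformation $p\mapsto p-\psi(x)/2$ turns it into

$$\sum_{\mu\in W\lambda}e^{\langle p,\mu\rangle}\prod_{\alpha(\mu)=1}\sigma_\alpha(m_\alpha)\sqrt{\wp_\alpha(m_\alpha)-\wp_\alpha(\alpha(x))},$$

where $\wp_\alpha$ is the Weierstrass function of $\Gamma_\alpha$. In type $A$ these are the Hamiltonians of Ruijsenaars and Schneider in the center of mass frame.

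**Example 6.2.** Take case (I) with the standard lattice. Let $\alpha$ be a long root (any root if $R$ is simply laced), and put

$$m=m_\alpha,\qquad \bar m=\tfrac12\sum_{\beta>0}m_\beta\,\beta(\alpha^\vee)^2,\qquad\Phi(z)=\frac{\sigma(z+m-\bar m)\,\sigma(m)}{\sigma(z+m)\,\sigma(m-\bar m)},$$

assuming $m-\bar m\notin\Lambda$. Consider

$$\mathcal H=\sum_{\alpha\ \mathrm{long}}r_{\alpha^\vee}(x)\,\big(e^{\langle p,\alpha^\vee\rangle}-\Phi(\alpha(x))\big).\tag{6.1}$$

Up to normalization, this is the classical limit of the quasi-minuscule operator of [KH2]; see also [C].

By $W$-invariance, $\langle\kappa(\gamma),\alpha^\vee\rangle=\bar m\,\eta(\alpha(\gamma))$. Hence $r_{\alpha^\vee}\Phi(\alpha(x))$ is $\Gamma$-periodic, and $\Phi=e^{-k_\Pi}$ on each mirror $\Pi$ of $\alpha$. The poles of $\Phi$ are cancelled by the factor $c_\alpha^2$ of $r_{\alpha^\vee}$.

At a mirror of $\alpha$, the parenthesis in (6.1) vanishes on $\Sigma_\Pi$, which lowers the double pole of $r_{\alpha^\vee}$ to a simple one. At the mirrors of $\beta\ne\pm\alpha$ we have $|\beta(\alpha^\vee)|\le1$. So every term has at most simple poles, and $\mathcal H$ is a global section by Lemma 4.1(b).

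For $R=E_8$ we have $\bar m=30m$, and the lattice $Q^\vee$ is unimodular. By Theorem 3.4, the generic level sets are principally polarized abelian varieties of dimension $8$. The generic solution of (6.1) is given by (3.1), with weights $1,2,2,3,3,4,4,5,6$ and with $t$ moving along a line. The function $\Theta_0$ is the Riemann theta function of $Z_b$, up to an affine change of variables and a nonvanishing factor.

**Example 6.3.** In case (II), let $\omega_0,\dots,\omega_3$ be the half-periods of $\Lambda$, including $0$, and let $e_i$ be the standard basis of $\mathbb Z^n$. The classical van Diejen Hamiltonian [vD] has the form

$$\sum_{i=1}^n(E^{e_i}+E^{-e_i})+\sum_{r=0}^3C_r\prod_{i=1}^n\big(\wp(m)-\wp(x_i+\omega_r)\big).$$

Along $x_i=\omega_r$, the double poles of $r_{e_i}$, of $r_{-e_i}$ and of the $r$-th product all have coefficients proportional to $\prod_{l\ne i}(\wp(m)-\wp(x_l+\omega_r))$. The constants $C_r$ are those for which these double poles cancel at $y=1$. All remaining poles at the mirrors are simple, so Lemma 4.1(b) again gives a global section.

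**Example 6.4.** In Section 5, suppose that $m_\Pi=m_\alpha$ depends only on the $W$-orbit of the root. Substituting (5.1) shows that

$$\tfrac12(p,p)-\tfrac18\sum_{\alpha>0}(\alpha,\alpha)\,m_\alpha^2\,\wp_\alpha(\alpha(x))$$

is a global section. This is the elliptic CM Hamiltonian, untwisted or twisted according to the choice of $\Gamma$. For $R=C_n$ and $\Gamma=\Lambda^n$, the mirrors of the long roots form four orbits. Giving them independent couplings yields the Inozemtsev model.

We close with an analog of the Langlands duality of Hitchin systems [DoP].

**Corollary 6.5.** *Let $R$ be simply laced of rank at least two. Consider the RS model* (I), *or the CM model of Example 6.4, for the two lattices*

$$\Gamma=Q^\vee+\tau Q^\vee\qquad\text{and}\qquad\Gamma'=P^\vee+\tau P^\vee,$$

*with the same coupling. The two models can be given the same Hamiltonians $H_i$, and for $b\in B$ their completed level sets $Z_b$ and $Z_b'$ are dual abelian varieties.*

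*Proof.* Every coroot is primitive in $P^\vee$, so $\Gamma'_\alpha=\Gamma_\alpha$. The two sheaves are therefore defined by the same mirrors and the same local conditions. The group $K=\Gamma'/\Gamma$ acts on $X$ by translations which commute with $W$. It acts on $M$ by Poisson automorphisms, and $M'=M/K$. The Hamiltonians of $M'$ have the symbols $h_i$, so they serve for $M$ as well. Thus $Z_b'=Z_b/K$.

The action of $K$ on $Z_b$ commutes with the flows, so it is by translations. It is faithful, since it is faithful on $Y$. The divisor class group of the weighted projective space $Y$ is $\mathbb Z$, so $K$ preserves the class of the divisor $D$ in Theorem 3.4(b). Hence $K$ lies in the kernel of the polarization $Z_b\to\operatorname{Pic}^0(Z_b)$. By that theorem, the kernel has order $|P^\vee/Q^\vee|^2=|K|$. Therefore $Z_b/K\cong\operatorname{Pic}^0(Z_b)$. $\square$
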